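# The ECH index inequality without nondegeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hutchings proved the ECH index inequality in symplectic cobordisms assuming that all Reeb orbits are nondegenerate. We prove it for all finite-energy curves, with no hypothesis on the Reeb orbits. The ends of such curves may converge slowly, or may have no unique limit orbit. We show that a simple curve nevertheless has finitely many singularities, and that its ECH index does not depend on the choice of limit orbits. We also remove the nondegeneracy hypothesis from Hutchings's inequality for unions and multiple covers, his Euler characteristic bound, and his theorem that $J_+\ge0$.

## 1. Introduction

### 1.1 Known results

For a simple holomorphic curve $C$ in a four-dimensional cobordism with nondegenerate Reeb orbits, Hutchings [H1; H2, Theorem 4.15] proved
$$\operatorname{ind}(C)\le I(C)-2\delta(C),$$
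with partition conditions in the case of equality. Under the same hypothesis he proved an inequality for unions [H2, Theorem 5.1], an Euler characteristic bound [H2, Proposition 6.9], and $J_+\ge0$ [H2, Theorem 6.6].

Still for nondegenerate orbits, sharper forms follow from Siefring's intersection theory [S2], and Cristofaro-Gardiner, Hind and McDuff [CGHM] gave a refined index inequality. For Morse–Bott orbits there is the intersection theory of Siefring and Wendl [W1, §4]. Yao [Y] proved an index inequality for Morse–Bott circles of orbits. Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu [CGHHL] defined $I$ for degenerate contact forms and estimated its change under perturbation.

To my knowledge, neither the index inequality nor the finiteness of $\delta(C)$ was known for general curves beyond the Morse–Bott case. The existing proofs use exponential asymptotics [S1], which fail in general: Siefring [S3] constructed finite-energy planes whose limit set is a torus. Degeneracy also cannot always be perturbed away. Cieliebak and Volkov [CV] found stable Hamiltonian structures that cannot be $C^2$-approximated by nondegenerate ones.

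### 1.2 Definitions

Let $X$ be a completed symplectic cobordism between closed three-manifolds $Y_\pm$ with stable Hamiltonian structures, and let $J$ be admissible, as in [H2, §4.1]. Symplectizations are allowed. We write $r$ for the $\mathbb R$-coordinate on the ends of $X$, and use $c_\tau$ and $Q_\tau$ as in [H2]. **Nothing is assumed about the Reeb orbits, and $J$ need not be generic.**

A *positive end of period $T$* is a holomorphic map $u=(a,f):[0,\infty)\times\mathbb R/T\mathbb Z\to\mathbb R\times Y$ with the following property.

**(E)** Every sequence $s_k\to\infty$ has a subsequence along which
$$\big(a(s+s_k,t)-a(s_k,0),\,f(s+s_k,t)\big)\to(s,x(t))\quad\text{in }C^\infty_{loc},$$
where $x$ is a $T$-periodic Reeb trajectory.

A *negative end* is one that becomes positive under $r\mapsto-r$. This reflection replaces $(\lambda,\omega)$ by $(-\lambda,\omega)$, and reverses the Reeb flow and the orientation of $Y$. It changes the signs of rotation numbers, linking numbers and writhes. We use it throughout to treat negative ends as positive ones.

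A *curve* is a holomorphic map to $X$ from a finitely punctured closed Riemann surface, nonconstant on each component, with a positive or negative end at each puncture. By Hofer's theorem, every non-removable puncture of a map of finite Hofer energy is such an end ([Ho]; see [BEHWZ] and [W2, Lecture 9] for stable Hamiltonian structures).

A *current* is a finite sum $\mathcal C=\sum d_iC_i$ of distinct simple irreducible curves with positive integer coefficients. Its ends are those of the $C_i$, each listed $d_i$ times.

A *limit* of $\mathcal C$ is a sequence of levels $r_k^\pm\to\pm\infty$ along which the slices of every end converge to a cover of an embedded Reeb orbit. Every sequence of levels tending to $\pm\infty$ has such a subsequence. A limit determines orbit sets $\alpha^\pm$. For large $k$ it also determines a class $Z_k\in H_2(X,\alpha^+,\alpha^-)$: cut $\mathcal C$ at the levels $r_k^\pm$, and join the slices to the orbits inside tubular neighbourhoods. If every end converges to a single orbit, this is the usual class $[\mathcal C]$.

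Fix a limit, and a trivialization $\tau$ of $\xi$ over its orbits. The letter $\gamma$ runs over the embedded orbits of $\alpha^+$ and of $\alpha^-$, counted separately, and $m_\gamma$ is the multiplicity of $\gamma$. Let $\theta_\gamma$ be the rotation number of $\gamma$ if $\gamma$ belongs to $\alpha^+$, and minus the rotation number if it belongs to $\alpha^-$. For an end $e$ of multiplicity $q_e$ at $\gamma$, put
$$\theta_e=q_e\theta_\gamma,\qquad \rho_e=\lfloor\theta_e\rfloor,\qquad b_e=\gcd(q_e,\rho_e).$$
Call $e$ *resonant* if $\theta_e\in\mathbb Z$. Following [CGHHL], let $\operatorname{cz}(x)=\lfloor x\rfloor+\lceil x\rceil$. Define
$$\begin{aligned}
\operatorname{ind}(C)&=-\chi(C)+2c_\tau(Z_k)+\sum_e\operatorname{cz}(\theta_e),\\
I(\mathcal C)&=c_\tau(Z_k)+Q_\tau(Z_k)+\sum_\gamma\sum_{l=1}^{m_\gamma}\operatorname{cz}(l\theta_\gamma),\\
J_0(\mathcal C)&=-c_\tau(Z_k)+Q_\tau(Z_k)+\sum_\gamma\sum_{l=1}^{m_\gamma-1}\operatorname{cz}(l\theta_\gamma),\\
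J_+(\mathcal C)&=J_0(\mathcal C)+|\alpha^+|-|\alpha^-|,
\end{aligned}$$
where $|\alpha|=\sum_{\gamma\in\alpha}\big(1+\#\{1\le l<m_\gamma: l\theta_\gamma\in\mathbb Z\}\big)$. For nondegenerate orbits these are exactly the definitions in [H2].

Let $\Lambda_\gamma:[0,m_\gamma]\to\mathbb R$ be the concave function whose graph starts at the origin and has the edge vectors $(q_e,\rho_e)$, for the ends at $\gamma$, in order of decreasing slope. Let $B_\gamma$ count the lattice points $(l,y)$ with $1\le l\le m_\gamma$ and $\Lambda_\gamma(l)<y\le l\theta_\gamma$. Such a point has weight $1$ if $y=l\theta_\gamma$, and weight $2$ otherwise. Set
$$D_\gamma=B_\gamma+\sum_{e\text{ resonant}}(b_e-1)+2\sum_{e\text{ nonresonant}}(b_e-1)\ \ge0,$$
where the sums are over the ends at $\gamma$.

### 1.3 Results

**Theorem A.** *A simple curve has only finitely many non-immersed points and double points. In particular, two distinct simple irreducible curves meet in finitely many points.*

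So the usual positive counts $\delta(C)$ and $C\cdot C'$ are finite. For a simple irreducible curve $C$ of genus $g$ with $h_0$ resonant ends, put
$$N(C)=\tfrac12\big(2g-2+\operatorname{ind}(C)+h_0+4\delta(C)\big)+\sum_e(b_e-1).$$

**Theorem B (index inequality).** *For large $k$, the numbers $\operatorname{ind}$, $I$ and $J_0$ depend neither on $k$ nor on the limit. For every simple curve $C$ and every limit,*
$$\operatorname{ind}(C)\le I(C)-2\delta(C)-\sum_\gamma D_\gamma.\tag{1}$$
*More generally, for every current $\mathcal C=\sum d_iC_i$ and every limit,*
$$I(\mathcal C)\ge\sum_i d_i\big(\operatorname{ind}(C_i)+2\delta(C_i)\big)+\sum_i d_i(d_i-1)N(C_i)+2\sum_{i<j}d_id_j\,C_i\cdot C_j+\sum_\gamma D_\gamma.\tag{2}$$

We have $D_\gamma=0$ exactly when all the $(q_e,\rho_e)$ are primitive and $\Lambda_\gamma$ is the highest concave lattice path weakly below the line of slope $\theta_\gamma$. For nondegenerate orbits this is Hutchings's partition condition.

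For simple irreducible $C$, let $h_1(C)$ be the number of ends of odd multiplicity at orbits with $\theta_\gamma\in\frac12+\mathbb Z$. Put $C\cdot C=N(C)+\frac12h_1(C)$, and extend the product bilinearly to currents. For nondegenerate orbits, $C\cdot C$ is Hutchings's self-intersection number plus $\sum_e(b_e-1)$.

**Theorem C.** *The following hold for every limit of the currents involved.*

*(a) For any currents, $I(\mathcal C+\mathcal C')\ge I(\mathcal C)+I(\mathcal C')+2\,\mathcal C\cdot\mathcal C'$.*

*(b) For a simple curve,*
$$J_0(C)\ge-\chi(C)+2\delta(C)+\sum_e(b_e-1)+\sum_\gamma\sum_{l=1}^{m_\gamma-1}\big(\operatorname{cz}(l\theta_\gamma)-\operatorname{cz}(\Lambda_\gamma(l))\big).$$
*Every term in the sums is nonnegative.*

*(c) In the symplectization of any contact form on a closed three-manifold, every current satisfies $J_+(\mathcal C)\ge0$.*

What is new is the absence of any hypothesis on the orbits or on the convergence of the ends. For nondegenerate orbits the correction terms can be extracted from [H2, S2, CGHM], and I claim no novelty for them there. For degenerate ends, $\operatorname{ind}$ means the number given by the formula above; nothing is asserted about smoothness of moduli spaces. Other conventions for the Conley–Zehnder index are covered by the remark at the end of §6.

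**Method.** Two ends may approach each other and separate infinitely often, so we study each maximal interval on which they are close. At both endpoints of a bounded interval, the ends are near two distinct neighbouring periodic trajectories. This forces the same relative winding number at both endpoints, and hence excludes intersections in between. There are only finitely many unbounded intervals, and the similarity principle handles these. In both cases we obtain a Harnack inequality, which replaces the exponential asymptotic formula.

## 2. Linear preliminaries

Let $x$ be a $T$-periodic trajectory and $\tau$ a unitary trivialization of $x^*\xi$. The linearized flow is $\dot\eta=iS(t)\eta$, with $S(t)$ real symmetric. Its rotation number $\operatorname{rot}_\tau(x)$ over one period depends continuously on $S$. Every nonzero $T$-periodic solution has winding number $\operatorname{rot}_\tau(x)$.

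Let $A=-i\partial_t-S$, acting on $L^2(\mathbb R/T\mathbb Z,\mathbb C)$. We use the following facts from [HWZ, §3], which do not require nondegeneracy. Eigenfunctions of $A$ are nowhere zero. Their winding number is a nondecreasing function of the eigenvalue. Each integer $n$ is the winding number of exactly two eigenvalues $\mu_n^-\le\mu_n^+$, counted with multiplicity. In particular $\mu_n^+<\mu_{n+1}^-$. Let $V_n$ be the two-dimensional span of the corresponding eigenfunctions.

**Lemma 1.** *(a) If $n>\operatorname{rot}_\tau(x)$, then $\mu_n^->0$.*

*(b) Let $w$ be a nowhere zero solution of $\partial_sw=Aw$ on $\mathbb R\times\mathbb R/T\mathbb Z$, with winding number $n$ and $|w|\le Ke^{K|s|}$. Then $w(s,\cdot)\in V_n$ for all $s$.*

*Proof.* (a) An eigenfunction with eigenvalue $\mu$ and winding number $n$ solves $\dot\eta=i(S+\mu)\eta$, so this equation has rotation number $n$. Comparing the equations for $\arg\eta$ shows that the rotation number is nondecreasing in $\mu$. So $\mu\le0$ implies $n\le\operatorname{rot}_\tau(x)$.

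(b) Expand $w=\sum_\mu e^{\mu s}\eta_\mu$, with $\eta_\mu$ in the $\mu$-eigenspace. The growth bound forces $\eta_\mu=0$ for $|\mu|>K$, so the sum is finite. Its top and bottom terms dominate as $s\to+\infty$ and $s\to-\infty$ respectively. Both therefore have winding number $n$, and by monotonicity so do all the terms. ∎

**Lemma 2.** *For $b\in L^\infty(\mathbb R\times\mathbb R/T\mathbb Z,\mathbb C)$ there is a continuous function $\varphi$, in $W^{1,p}_{loc}$ for all $p<\infty$, with $(\partial_s+i\partial_t)\varphi=b$ and*
$$|\varphi(s,t)-\varphi(s',t')|\le K_T\|b\|_\infty(1+|s-s'|).$$

*Proof.* Let $b_0(s)$ be the mean of $b(s,\cdot)$. The kernel
$$\Gamma(s,t)=\frac1{2T}\Big(\coth\frac{\pi(s+it)}T-\operatorname{sign}s\Big)$$
is integrable on the cylinder, and $(\partial_s+i\partial_t)(\Gamma*b)=b-b_0$. Take $\varphi=\Gamma*b+\int_0^sb_0$. The stated regularity is elliptic regularity. ∎

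## 3. The relative behaviour of two ends

### 3.1 Coordinates along one end

Let $u=(a,f)$ be a positive end of period $T$. By (E), its derivatives of every positive order are bounded. Moreover $u_s-\partial_r\to0$ and $u_t-R\to0$, where $R$ is the Reeb field. Let $\Omega(u)$ be the set of subsequential limits of the loops $f(s,\cdot)$ as $s\to\infty$. It is compact and connected, being the limit set of a precompact path of loops.

**Lemma 3.** *If some $x\in\Omega(u)$ has non-integer rotation number, then $\Omega(u)$ consists of time shifts of $x$. Consequently, for every end, the rotation number modulo $1$ is constant on $\Omega(u)$.*

*Proof.* The linearized return map of such an $x$ does not have eigenvalue $1$. So the time shifts of $x$ form an open and closed subset of the $T$-periodic trajectories. Now use connectedness. ∎

Fix a unitary connection $\nabla$ on $\xi$.

**Lemma 4.** *There are a unitary trivialization $\Phi$ of $f^*\xi$ and a real number $\vartheta=\vartheta(u)$ with the following properties.*

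- *All covariant derivatives of $\Phi$ are bounded, and $\nabla_s\Phi\to0$.*
- *Every subsequential limit $(x,\tau)$ of $(f(s,\cdot),\Phi(s,\cdot))$ has $\operatorname{rot}_\tau(x)=\vartheta$.*

*Proof.* In a unitary trivialization write $\nabla=d+i(g_1ds+g_2dt)$. After a gauge transformation, $g_2$ depends only on $s$, and $g_1(s,\cdot)$ has mean zero. Let $\Phi$ be this trivialization.

The function $F=g_2'-\partial_tg_1$ is, up to a constant factor, the curvature of $\nabla$ evaluated on $(f_s,f_t)$. So it tends to zero with all derivatives. Since $g_2'$ is the mean of $F$, the functions $g_2'$ and $g_1$ also tend to zero with all derivatives. It remains to control $g_2$ itself.

For a $T$-periodic trajectory $x$, write $\nabla_t=\partial_t+ig_\tau$ in a trivialization $\tau$, and put
$$\beta(x)=\operatorname{rot}_\tau(x)+\frac1{2\pi}\int_0^Tg_\tau\,dt.$$
This is independent of $\tau$, and continuous on the compact set of $T$-periodic trajectories. Extend $\beta$ to a bounded continuous function on all $C^1$ loops, and set
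$$\vartheta(s)=\beta(f(s,\cdot))-Tg_2(s)/2\pi.$$
If $f(s_k,\cdot)\to x$, continuity of holonomy shows that $\vartheta(s_k)$ converges modulo $1$ to the rotation number of $x$. By Lemma 3, $\vartheta(s)$ converges in $\mathbb R/\mathbb Z$. Being continuous, it converges in $\mathbb R$ to some $\vartheta$. Hence $g_2$ is bounded, and both assertions follow. ∎

Let $\mathcal L$ be the compact set of all the limits $(x,\tau)$ in Lemma 4 and their time shifts. Fix a metric on $Y$. For $z=(s,t)$ and $w\in\mathbb C$ define
$$E(z,w)=\big(a(z),\ \exp_{f(z)}\Phi(z)w\big).$$
For $s$ large and $|w|<\varepsilon_0$, with $\varepsilon_0$ small, $E$ is a local diffeomorphism. Its derivatives and $(dE)^{-1}$ are uniformly bounded. Along $w=0$, the structure $E^*J$ is the standard one, $i\oplus i$.

### 3.2 Encounters

Let $v(\sigma,t)$ be a positive end with the same period $T$. We allow $v=u$. A *lift at $\sigma$* is a loop $(z,w)(t)$ such that $E(z,w)=v(\sigma,\cdot)$ and $z$ has degree one. Its *size* is $\max|w|$.

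**Lemma 5.** *There are $\varepsilon\in(0,\varepsilon_0/2)$ and $K$ with the following property. Suppose that lifts at $\sigma_k\to\infty$ have sizes converging to a number in $(0,\varepsilon]$. Then for large $k$ they satisfy $\max|w|\le K\min|w|$, and $w$ has winding number $\vartheta$.*

*Proof.* For $(x,\tau)\in\mathcal L$, use the coordinates $(t,w)\mapsto\exp_{x(t)}\tau(t)w$. Reeb trajectories near $x$ are graphs of solutions of
$$dw/dt=iS(t)w+O(|w|^2),\tag{3}$$
uniformly over $\mathcal L$. By Gronwall's inequality, small $T$-periodic solutions satisfy $\max|w|\le\frac K2\min|w|$ for a uniform $K$.

For small enough $\varepsilon$, every $T$-periodic solution with $0<\max|w|\le\varepsilon$ has winding number $\vartheta$. Otherwise, take counterexamples whose sizes tend to $0$, and divide each by its size. A subsequence converges to a nonzero periodic solution of the linearized equation of some element of $\mathcal L$. This solution has winding number $\vartheta$ by Lemma 4, a contradiction.

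Now take lifts as in the statement. The $r$-coordinate of $v(\sigma_k,\cdot)$ has oscillation tending to zero, and hence so does the $s$-coordinate of $z$. By (E) and Arzelà–Ascoli, every subsequence of the lifts has a further subsequence that converges, after translation, to a parametrization of the graph of one of these periodic solutions. The lemma follows. ∎

Fix this $\varepsilon$. Fix $\sigma_0$ so large that every lift of size exactly $\varepsilon$ at any $\sigma\ge\sigma_0$ satisfies the conclusion of Lemma 5.

By the uniform bounds on $E$, a lift of size less than $\varepsilon$ continues uniquely in $\sigma$, in both directions, until its size reaches $\varepsilon$ or $\sigma$ reaches $\sigma_0$. (The point $z$ stays in the region where $s$ is large, because $a(z)$ is the $r$-coordinate of $v$.) Call the resulting maximal family $(z,w)(\sigma,t)$ an *encounter*. Its derivatives are bounded independently of the encounter. Call it *decaying* if its interval is unbounded and $w\to0$.

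The preimages under $E$ of a given point that have $|w|\le\varepsilon$ are uniformly separated. They also lie over a single level circle of $a$, which has bounded diameter. So the number of lifts of size at most $\varepsilon$ at $\sigma$ is bounded independently of $\sigma$. In particular, **only finitely many encounters are unbounded or reach $\sigma_0$.**

**Proposition 6.** *There are $\sigma_1$ and $K$ such that the following hold for all encounters with $w\not\equiv0$, restricted to $\sigma\ge\sigma_1$.*

*(a) The function $w$ is nowhere zero, and*
$$\big|\log|w(\sigma,t)|-\log|w(\sigma',t')|\big|\le K(1+|\sigma-\sigma'|).\tag{4}$$

*(b) Let $(z_k,w_k)$ be such encounters, with $\sigma_k\to\infty$ and $w_k(\sigma_k,\cdot)\to0$. Then a subsequence of $w_k(\sigma_k+\cdot,\cdot)/\|w_k(\sigma_k,\cdot)\|_{L^2}$ converges in $C^\infty_{loc}$ to a nowhere zero solution of $\partial_\sigma w=Aw$ with values in some $V_n$. Here $A$ is the operator of an element of $\mathcal L$.*

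*(c) The winding number of $w$ is at most $\vartheta$. It equals $\vartheta$ if the encounter is not decaying.*

*Proof.* The map $(z,w)$ is holomorphic for $\hat J=E^*J$, and $\hat J(z,0)=i\oplus i$. Expanding $\hat J$ in $w$ and taking the second component of the equation gives
$$w_\sigma+iw_t+\hat Sw=0,\qquad \hat S\eta=\operatorname{pr}_2\Big[\Big(\int_0^1D_w\hat J(z,cw)\eta\,dc\Big)\partial_t(z,w)\Big].\tag{5}$$
The real-linear coefficient $\hat S$ is uniformly bounded.

(a) Put $b=(w_\sigma+iw_t)/w$ where $w$ is defined and nonzero, and $b=0$ elsewhere. Let $\varphi$ be given by Lemma 2. Then $h=e^{-\varphi}w$ is holomorphic. It suffices to prove (a) for $h$.

Suppose the encounter is bounded and has size $\varepsilon$ at both endpoints. By the choice of $\sigma_0$, the function $h$ has winding number $\vartheta$ on both boundary circles. By the argument principle it has no zeros. The harmonic function $\log|h|-2\pi\vartheta\sigma/T$ then has the same mean on every circle. By Lemmas 2 and 5, its oscillation on each boundary circle is uniformly bounded. By the maximum principle, it differs from its mean by a uniformly bounded amount everywhere. This gives (4), with a constant independent of the encounter.

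Suppose the encounter is unbounded. Since $|w|\le\varepsilon$, the function $h$ grows at most exponentially. So it is meromorphic at the puncture, in the coordinate $e^{-2\pi(\sigma+it)/T}$. Thus
$$h=ce^{2\pi n(\sigma+it)/T}(1+o(1))$$
with $c\ne0$ and $n\in\mathbb Z$. This proves (a) for large $\sigma$.

There are finitely many unbounded encounters, and finitely many bounded encounters that reach $\sigma_0$. Choose $\sigma_1$ large enough for the former, and beyond the endpoints of the latter.

(b) By (4), the distance from $\sigma_k$ to the endpoints of the interval tends to infinity, and $w_k(\sigma_k+\cdot,\cdot)\to0$ locally uniformly. Translate and pass to a subsequence. Then $(z_k,w_k)$ converges smoothly on compact sets to $((\sigma,t),0)$, and $E$ converges to $(s,\exp_{x(t)}\tau(t)w)$ for some $(x,\tau)\in\mathcal L$.

In these limit coordinates,
$$R=(1+O(|w|))\partial_t+\big(iSw+O(|w|^2)\big),\qquad JR=-\partial_s.$$
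Hence $\operatorname{pr}_2(J\partial_t)=Sw+O(|w|^2)$. So the coefficients $\hat S$ in (5) converge in $C^\infty_{loc}$ to $S(t)$.

By (4), the absolute values of the normalized functions lie between $e^{-K'(1+|\sigma|)}$ and $e^{K'(1+|\sigma|)}$. Elliptic estimates give a subsequence converging to a solution of $\partial_\sigma w=Aw$ with the same bounds. Apply Lemma 1(b).

(c) For an encounter that is not decaying, Lemma 5 gives winding number $\vartheta$. Suppose a decaying encounter has winding number $n>\vartheta$. By (b) and Lemma 1(a), every sequence $\sigma_k\to\infty$ has a subsequence along which $\frac d{d\sigma}\log\|w(\sigma,\cdot)\|_{L^2}$ has a positive limit. So $\|w(\sigma,\cdot)\|_{L^2}$ is eventually increasing. This contradicts $w\to0$. ∎

## 4. Sheets and the proof of Theorem A

Let $\gamma$ be an embedded orbit with period $T_0$, unitary trivialization $\tau$ and rotation number $\theta$. Near $\mathbb R\times\gamma$ use the coordinates $(r,t,y)\mapsto(r,\exp_{\gamma(t)}\tau(t)y)$.

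Suppose the slices of an end at levels $r_k\to\infty$ converge to $\gamma^q$. By (E), over intervals $|r-r_k|\le L_k$ with $L_k\to\infty$, the end is a graph $y=U(r,t)$. Here $U$ is $qT_0$-periodic in $t$, and $U(r_k+\cdot,\cdot)\to0$ in $C^\infty_{loc}$. We suppress the dependence of $U$ on $k$. The $q$ functions
$$U_j(r,t)=U(r,t+jT_0),\qquad j\in\mathbb Z/q,$$
are the *sheets* of the end.

**Proposition 7.** *Let $U$ and $U'$ be sheets at $\gamma$ of two ends, possibly the same, along the levels $r_k$. Let $p$ be a common multiple of the two multiplicities, and put $W_k=(U'-U)(r_k+\cdot,\cdot)$. After passing to a subsequence, one of the following holds.*

*(i) Each $W_k$ vanishes identically near $r=0$.*

*(ii) The functions $W_k/\|W_k(0,\cdot)\|_{L^2}$ converge in $C^\infty_{loc}$ to a nowhere zero solution of $\partial_rW=AW$ with values in $V_n$. Here $A$ is the operator of $\gamma^p$, and $n\le p\theta$.*

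*Proof.* Let $u$ and $v$ be the covers of the two ends with period $T=pT_0$. Pass to a subsequence so that their translates at these levels converge, and so does $\Phi$.

Points of the two sheets over the same $(r,t)$ become arbitrarily close. By the inverse function theorem, they determine lifts $(z_k,w_k)$ of $v$ with sizes tending to zero, on intervals with lengths tending to infinity. These lifts belong to encounters. If $w_k\equiv0$ along a subsequence, we get (i). Otherwise Proposition 6 applies.

The function $y-U(r,t)$, evaluated at $E(z,w)$, vanishes for $w=0$. So it equals $G_k(z,w)w$, where the matrix $G_k$ is the integral of its $w$-derivative along the segment from $0$ to $w$. The $G_k$ converge in $C^\infty_{loc}$ to the unitary transition function from the limit of $\Phi$ to $\tau$. Thus $W_k=G_kw_k$, up to changes of variables that converge to a translation.

A unitary change of trivialization conjugates the operator $A$. It also shifts all winding numbers and the rotation number by the same integer. So (ii) follows from Proposition 6(b) and (c). Moreover, for large $k$,
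$$p\theta-\operatorname{wind}(W_k)=\vartheta(u)-\operatorname{wind}(w_k).\tag{6}$$
∎

**Proof of Theorem A.** By the local theory of holomorphic curves [MW], a simple curve has finitely many non-immersed points and double points in any compact part of its domain. By (E), the curve is proper, and it is immersed near its punctures.

If the theorem fails, there are therefore double points at levels $r_k\to\infty$, between two fixed ends which may be equal. Pass to a subsequence along which the slices of both ends converge. The two limit orbits share a point, so they cover the same embedded orbit. The double points are then zeros of $W_k(0,\cdot)$ for two different sheets. This excludes alternative (ii) of Proposition 7. The local finiteness just quoted excludes (i), a contradiction. ∎

## 5. Linking bounds and intersection numbers

Fix finitely many distinct simple irreducible curves and a common limit. For two different sheets $U,U'$ at the same orbit, set
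$$\nu(U,U')=\frac1p\operatorname{wind}\big((U'-U)(r_k,\cdot)|_{[0,pT_0]}\big),$$
where $p$ is any common multiple of their multiplicities. This is unchanged when both sheets are shifted by $T_0$.

Pass to a subsequence along which Proposition 7(ii) holds for all pairs of different sheets, and the trivializations $\Phi$ of all the ends converge. For large $k$, every $\nu$ is then independent of $k$.

For ends $e,e'$ at the same orbit, possibly equal, define
$$\Delta(e,e')=\sum_{U\ne U'}\Big(\max\Big(\frac{\rho_e}{q_e},\frac{\rho_{e'}}{q_{e'}}\Big)-\nu(U,U')\Big),$$
where $U$ runs over the sheets of $e$, and $U'$ over those of $e'$. For ends at different orbits put $\Delta(e,e')=0$.

**Lemma 8.** *We have $\Delta(e,e')\ge0$ and $\Delta(e,e)\ge b_e-1$.*

*Proof.* We first show that every summand is nonnegative. If either end is resonant, the maximum equals $\theta_\gamma$, and $\nu\le\theta_\gamma$ by Proposition 7.

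Suppose neither end is resonant. By Lemma 3 both converge to covers of $\gamma$, so their sheets are defined for all large $r$. Let $W$ be one of $U$, $U'$ and $U'-U$. Since $0$ is the sheet of the trivial cylinder, Proposition 7 applies to $W$ along every sequence of levels. By connectedness, $W$ is either identically zero for large $r$ or nowhere zero for large $r$.

In the second case, its winding number $n(W)$ over $pT_0$ is at most $p\theta_\gamma$. Also, all limit points of $\frac d{dr}\log\|W(r,\cdot)\|_{L^2}$ lie in $[\mu^-_{n(W)},\mu^+_{n(W)}]$.

Now $\|U'-U\|\le\|U\|+\|U'\|$ and $\mu_n^+<\mu_{n+1}^-$. Comparing exponential rates gives $n(U'-U)\le n(W)$ for some nonzero $W\in\{U,U'\}$, say $W=U$. The winding number of $U$ over $q_eT_0$ is an integer that is at most $\theta_e$, hence at most $\rho_e$. So $\nu(U,U')\le\rho_e/q_e$, as required.

For the second claim drop the subscript $e$. Let $n_j$ be the winding number of $U_j-U_0$ over $qT_0$. Then
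$$\Delta(e,e)=\sum_{j=1}^{q-1}(\rho-n_j),$$
and each term is nonnegative. The space $V_\rho$ for $\gamma^q$ is the pullback of the space $V_{\rho/b}$ for $\gamma^{q/b}$, since it contains that pullback and both have dimension two. Its elements therefore have period $(q/b)T_0$.

If $j$ is a multiple of $q/b$, it follows that $U_j-U_0$ is $L^2$-orthogonal to $V_\rho$. Its normalized limit is a nonzero element of $V_{n_j}$, so $n_j\ne\rho$. There are $b-1$ such values of $j$. ∎

**Lemma 9.** *The number $\Delta(e,e')$ is independent of the limit and of the subsequence.*

*Proof.* By Lemma 3, resonance does not depend on the limit. If neither end is resonant, both have unique limit orbits. Their sheets are then defined and disjoint at all large levels, so the numbers $\nu$ do not depend on the level.

Suppose one end is resonant. If the ends have opposite signs or incommensurable periods $T_e,T_{e'}$, then $\Delta(e,e')=0$ for every limit. Otherwise fix a common multiple $T$ of the periods, and let $u,v$ be the covers of $e,e'$ with period $T$. We claim that
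$$\frac{T^2}{T_eT_{e'}}\,\Delta(e,e')=\sum\big(\vartheta(u)-\operatorname{wind}(w)\big),\tag{7}$$
where the sum is over the finitely many decaying encounters with $w\not\equiv0$. The right side does not involve a limit, so this claim proves the lemma.

If $e$ and $e'$ are at different orbits in the given limit, there is no decaying encounter, and both sides vanish.

Suppose both are at $\gamma$, and write $T=pT_0$. As in Proposition 7, the pairs $(U_j,U'_0)$ for $j\in\mathbb Z/p$ give $p$ distinct lifts at the $k$-th level, with sizes tending to zero. Since $\gamma$ is embedded and $E$ is locally injective, any sequence of lifts at these levels with sizes tending to zero is eventually among them. So, for large $k$, each decaying encounter occurs exactly once in this list.

The encounters with $w\equiv0$ are those that pair a sheet with itself. By (6), each of the others has
$$\vartheta(u)-\operatorname{wind}(w)=p\big(\theta_\gamma-\nu(U_j,U_0')\big).$$
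By Proposition 6(c), this vanishes unless the encounter is decaying. Summing over $j$, and using the shift invariance of $\nu$, shows that the right side of (7) is $p^2\Delta(e,e')/(q_eq_{e'})$. This equals the left side. ∎

Following Siefring [S2], define for currents
$$M_\gamma(\mathcal C,\mathcal C')=\sum_{e,e'}\max(q_e\rho_{e'},q_{e'}\rho_e),\qquad \mathcal C*\mathcal C'=Q_\tau(Z_k,Z'_k)+\sum_\gamma M_\gamma(\mathcal C,\mathcal C').$$
Here $e$ and $e'$ run over the ends at $\gamma$ of $\mathcal C$ and $\mathcal C'$ respectively. Also put
$$\kappa(\mathcal C)=c_\tau(Z_k)+\sum_e\rho_e.$$
The product $*$ is bilinear, and $\kappa$ is linear. If $n_{nr}$ denotes the number of nonresonant ends, then
$$\operatorname{ind}(C)=-\chi(C)+2\kappa(C)+n_{nr}(C).\tag{8}$$

**Proposition 10.** *For large $k$, the values of $\kappa$ and $*$ are independent of $k$ and of the limit. If $C$ and $C'$ are distinct, simple and irreducible, then*
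$$C*C'\ge C\cdot C'.\tag{9}$$
*If $C$ is simple, then*
$$C*C\ge\kappa(C)-\chi(C)+2\delta(C)+\sum_e(b_e-1).\tag{10}$$
*For irreducible $C$, the right side of (10) equals $N(C)$.*

*Proof.* By Theorem A, for large $k$ all singularities and intersections lie between the levels $r_k^\pm$, and the slices are disjoint braids. Their total writhe $w_\tau$ and total linking number $\ell_\tau$ are the sums of $\nu$ over the relevant ordered pairs of different sheets. The reflection of the negative ends supplies the usual minus signs.

The definition of $Q_\tau$ and the relative adjunction formula [H1, §3; H2, Proposition 4.9] give
$$Q_\tau(Z_k,Z_k')=C\cdot C'-\ell_\tau,\qquad c_\tau(Z_k)=\chi(C)+Q_\tau(Z_k)+w_\tau-2\delta(C).$$
These are statements about the compact truncated curves and do not use nondegeneracy. Indeed, perturb the singularities to $\delta(C)$ positive nodes, and let $c^\perp$ be the relative Chern number of the normal bundle. Then $c_\tau=\chi+c^\perp$. Pushing off along a normal section that is $\tau$-constant on the boundary gives $Q_\tau+w_\tau=c^\perp+2\delta$.

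Substituting into the definition of $*$, we obtain
$$C*C'=C\cdot C'+\sum_{e,e'}\Delta(e,e'),\qquad C*C=\kappa(C)-\chi(C)+2\delta(C)+\sum_{e,e'}\Delta(e,e').\tag{11}$$
Lemma 8 now gives (9) and (10). The last assertion follows from (8) and $-\chi=2g-2+h_0+n_{nr}$.

Changing the trivialization over an end changes $c_\tau$ and $\rho_e$ by opposite integers. By Lemma 4, therefore,
$$\kappa(C)=c_\Phi(C)+\sum_e\lfloor\vartheta(e)\rfloor,$$
where $c_\Phi$ is the relative Chern number for the trivializations $\Phi$ of the ends. This expression does not involve a limit. By (11) and Lemma 9, the values of $*$ do not depend on the limit either.

We obtained these values along a subsequence. But every subsequence of every limit has a further subsequence of the kind used. So the integers $\kappa$ and $*$ take these values for all large $k$. ∎

## 6. Proofs of Theorems B and C

### 6.1 Two combinatorial lemmas

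These adapt the area argument and the induction in [H2, Lemmas 4.21 and 5.10] to arbitrary real $\theta$. We drop the subscript $\gamma$.

**Lemma 11.** *With $M=M_\gamma(\mathcal C,\mathcal C)$, and with sums over the ends at $\gamma$,*
$$\sum_{l=1}^{m-1}\operatorname{cz}(\Lambda(l))=M-\sum_e\rho_e,\tag{12}$$
$$\sum_{l=1}^{m}\operatorname{cz}(l\theta)=M+\sum_e\rho_e+\sum_{e\ \mathrm{nonresonant}}b_e+B.\tag{13}$$

*Proof.* Order the edges by decreasing slope. Then
$$M=\sum_e\rho_e\Big(q_e+2\sum_{e'>e}q_{e'}\Big)=2\int_0^m\Lambda=2\sum_{l=1}^{m-1}\Lambda(l)+\Lambda(m).$$
The function $\operatorname{cz}(x)-2x$ is odd, is $1$-periodic, and vanishes on $\mathbb Z$. Reflecting each edge in its midpoint shows that its values at the $\Lambda(l)$ sum to zero. Since $\Lambda(m)=\sum\rho_e$, this proves (12).

If $\Lambda(l)<l\theta$, then $\operatorname{cz}(l\theta)-\operatorname{cz}(\Lambda(l))$ counts the integers in $[\Lambda(l),l\theta]$, with weight $1$ at the endpoints and weight $2$ in the interior. The resonant edges form the part of $\Lambda$ on the line $y=\theta x$. So $\Lambda$ contains exactly $\sum_{\text{nonresonant}}b_e$ lattice points strictly below that line. Sum over $1\le l\le m$, and use (12) together with $\operatorname{cz}(\Lambda(m))=2\sum\rho_e$. This gives (13). ∎

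**Lemma 12.** *Let $\phi:\mathbb R\to\mathbb R$ be nondecreasing, with $\phi(x+1)=\phi(x)+1$. Fix $x_0\in\mathbb R$, and let $H(m)=\sum_{l=1}^m\phi(x_0+l\theta)$. If $\mathcal C$ and $\mathcal C'$ have total multiplicities $m$ and $m'$ at $\gamma$, then*
$$H(m+m')-H(m)-H(m')\ge M_\gamma(\mathcal C,\mathcal C').$$

*Proof.* This is a statement about two lists of multiplicities, and we induct on their total length. It is trivial if either list is empty. By symmetry, suppose that the smallest slope $\rho/q$ in the two lists occurs in the first. Deleting that entry decreases the right side by $q\sum_{e'}\rho_{e'}\le q\lfloor m'\theta\rfloor$. It decreases the left side by
$$\sum_{l=m-q+1}^m\big(\phi(x_0+l\theta+m'\theta)-\phi(x_0+l\theta)\big)\ge q\lfloor m'\theta\rfloor.$$
The claim follows from the inductive hypothesis. ∎

### 6.2 Proof of Theorem B

By (13),
$$I(\mathcal C)=\mathcal C*\mathcal C+\kappa(\mathcal C)+\sum_{e\text{ nonresonant}}b_e+\sum_\gamma B_\gamma.\tag{14}$$
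Directly from the definitions,
$$I(\mathcal C)-J_0(\mathcal C)=2\kappa(\mathcal C)+\sum_\gamma\operatorname{cz}\Big(\sum_{e\text{ at }\gamma}(\theta_e-\rho_e)\Big).\tag{15}$$

Deleting the resonant ends does not change $B_\gamma$, because it translates the relevant region by a lattice vector on the line $y=\theta_\gamma x$. It does not change the last sum in (15) either. By Lemma 3, the nonresonant ends have the same orbits and multiplicities in every limit. So (8), (14), (15) and Proposition 10 show that $\operatorname{ind}$, $I$ and $J_0$ are independent of the limit and of large $k$.

By Proposition 10,
$$\mathcal C*\mathcal C\ge\sum_id_i^2N(C_i)+2\sum_{i<j}d_id_j\,C_i\cdot C_j.$$
By (8) and the expression for $N$ in (10),
$$N(C_i)+\kappa(C_i)=\operatorname{ind}(C_i)+2\delta(C_i)-n_{nr}(C_i)+\sum_{e\text{ of }C_i}(b_e-1).$$
Substitute these into (14), writing $d_i^2=d_i(d_i-1)+d_i$. The contributions of the ends add up to
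$$\sum_e(b_e-1)+\sum_{e\text{ nonresonant}}(b_e-1)+\sum_\gamma B_\gamma=\sum_\gamma D_\gamma.$$
This proves (2). If all $d_i=1$, then $\delta(C)=\sum_i\delta(C_i)+\sum_{i<j}C_i\cdot C_j$, and (2) becomes (1). ∎

### 6.3 Proof of Theorem C

(a) Apply Lemma 12 with $\phi=\frac12\operatorname{cz}$ and $x_0=0$. This gives
$$I(\mathcal C+\mathcal C')-I(\mathcal C)-I(\mathcal C')\ge2\,\mathcal C*\mathcal C'.$$

At an orbit with $\theta\in\frac12+\mathbb Z$ we can do better. There $\operatorname{cz}(l\theta)=2l\theta$, so the Conley–Zehnder terms contribute exactly $2\theta mm'$ to the left side. Each difference
$$2\theta q_eq_{e'}-2\max(q_e\rho_{e'},q_{e'}\rho_e)$$
is nonnegative, and is at least $1$ when $q_e$ and $q_{e'}$ are both odd.

Write $\mathcal C=\sum d_iC_i$ and $\mathcal C'=\sum d_i'C_i$, with $d_i,d_i'\ge0$. Pairing each odd end with copies of itself improves the inequality by at least $\sum_i d_id_i'h_1(C_i)$. Now apply (9) and (10).

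(b) By (12),
$$J_0(C)=C*C-\kappa(C)+\sum_\gamma\sum_{l=1}^{m_\gamma-1}\big(\operatorname{cz}(l\theta_\gamma)-\operatorname{cz}(\Lambda_\gamma(l))\big).$$
Apply (10). The summands are nonnegative because $\operatorname{cz}$ is nondecreasing.

(c) The number $J_+$ is $-c_\tau+Q_\tau$ plus one term for each orbit. For positive and negative orbits respectively, these terms are
$$m+2\sum_{l=0}^{m-1}\lfloor l\theta\rfloor\qquad\text{and}\qquad-m+2\sum_{l=0}^{m-1}\lceil l\theta\rceil.\tag{16}$$
Apply Lemma 12 with $x_0=-\theta$, taking $\phi$ to be the floor or the ceiling. This gives
$$J_+(\mathcal C+\mathcal C')\ge J_+(\mathcal C)+J_+(\mathcal C')+2\,\mathcal C*\mathcal C'.\tag{17}$$

Next, use $l\theta\ge\Lambda(l)$ in (16). Exactly $m-\sum b_e$ of the numbers $\Lambda(1),\dots,\Lambda(m-1)$ are not integers. So by (12), the two terms in (16) are at least
$$M-\sum\rho_e+\sum b_e\qquad\text{and}\qquad M-\sum\rho_e-\sum b_e$$
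respectively. For simple irreducible $C$, combining this with (10) gives
$$J_+(C)\ge2\Big(g-1+\delta(C)+\sum_{e\text{ positive}}b_e\Big).$$
In a contact symplectization, $C$ has a positive end by the maximum principle. Hence $J_+(C)\ge0$.

If $C$ is not a trivial cylinder, some $\mathbb R$-translate $C'$ of $C$ is different from $C$. By (E), the given sequence of levels is also a limit for $C'$, with the same orbits, multiplicities and classes $Z_k$. So by (9),
$$C*C=C*C'\ge C\cdot C'\ge0.$$

Finally, write $\mathcal C=\mathcal T+C_1+\dots+C_n$. Here $\mathcal T$ is a sum of trivial cylinders, and the $C_i$ are nontrivial simple irreducible curves, not necessarily distinct. We have $J_+(\mathcal T)=0$ from the definition. All the products $C_i*C_j$ and $C_i*\mathcal T$ are nonnegative. Repeated use of (17) gives $J_+(\mathcal C)\ge0$. ∎

**Remark (other conventions).** Suppose that, for each $\gamma$, we add a fixed number $s_\gamma\in\{-1,0,1\}$ to $\operatorname{cz}(l\theta_\gamma)$ whenever $l\theta_\gamma\in\mathbb Z$. This includes the lower and the upper semicontinuous Conley–Zehnder indices. For a simple curve, $I-\operatorname{ind}$ then changes by $\sum_\gamma s_\gamma t_\gamma$, where
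$$t_\gamma=\#\{1\le l\le m_\gamma:l\theta_\gamma\in\mathbb Z\}-\#\{\text{resonant ends at }\gamma\}.$$
The number $t_\gamma$ equals $\sum_{\text{resonant}}(b_e-1)$ plus the number of points of weight $1$ in $B_\gamma$. Hence $0\le t_\gamma\le D_\gamma$. By (1), the inequality $\operatorname{ind}\le I-2\delta$ holds in each of these conventions.
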